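\documentclass[11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{palatino}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\bg}{\mathfrak{b}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Free Poincar\'e Inequalities and Free Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a conditional form of the free Poincar\'e inequality produces invertible transport maps in several noncommuting variables. A tuple with analytic conjugate variables which satisfies this inequality under semicircular smoothing generates a free group factor.

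The same conclusion holds when the free Bakry--\'Emery condition is satisfied, at the given law only, in all variables but one. The remaining variable may live on the line or on the circle, and no convexity is required of it. This covers non-convex matrix models at arbitrary coupling.
\end{abstract}

\maketitle

\section{Introduction}

Let $\nu(dx)=e^{-V(x)}dx$ be a probability measure on a Riemannian manifold. The Bakry--\'Emery condition $\mathrm{Hess}(V)+Ric\ge\rho>0$ yields the HWI, Log-Sobolev and transportation inequalities. At the bottom of this hierarchy (see \cite{OV}) is the Poincar\'e inequality
\[
\rho\,\Var_\nu(f)\le\int|\nabla f|^2d\nu .
\]

For one free variable, the analogous inequalities go back to \cite{BV,Bi,HPU}. Ledoux and Popescu \cite{LP} on the line, and Popescu \cite{P} on the circle, proved them directly from the monotone map which carries one measure onto another. A recurring theme of \cite{P} is that the curvature of the unitary group degenerates in one direction, and that the free inequalities survive this.

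In several variables, the existence of a transport map is itself the main problem. Let $X=(X_1,\dots,X_d)$ be self-adjoint generators of a tracial von Neumann algebra $(M,\tau)$, with conjugate variables $\xi_j$. This means that
\begin{equation}\label{e:sd}
\tau(\xi_jp)=(\tau\otimes\tau)(\partial_jp)
\end{equation}
for all polynomials $p$, where $\partial_j$ is the free difference quotient. When $\xi$ is the cyclic gradient of a potential $V$, these are the loop equations satisfied by the limits of the matrix model $e^{-N\Tr V}dX$. An invertible transport map to the semicircular law is a free semicircular family which generates $M$. It identifies $M$ with the free group factor $L(\F_d)$.

Guionnet and Shlyakhtenko \cite{GS} constructed such maps for small perturbations of the quadratic potential. This was extended to classes of uniformly convex potentials by Dabrowski, Guionnet and Shlyakhtenko \cite{DGS} and by Jekel \cite{J}, who also obtained conditional transport; see also \cite{JLS}. These results need control of the potential in all the variables, and on a whole region of tuples rather than at $X$ alone. There is an intrinsic curvature condition which involves only the law of $X$, namely
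\begin{equation}\label{e:be}
\Re\big[\partial_i\xi_j\big]_{j,i=1}^d\ \ge\ \kappa>0\qquad\text{in }M_d(M\bar\otimes M^{\op}).
\end{equation}
Conditions of this type are studied in \cite{CGP,Di1,Di2}. They give Poincar\'e inequalities, and a free Obata theorem in which a semicircular factor splits off when the inequality is saturated. To our knowledge it was not known whether \eqref{e:be} determines $M$.

We prove that it does, and that a Poincar\'e inequality is already enough. Throughout, the $\xi_j$ are assumed to be convergent power series. Let $S$ be a free semicircular family which is free from $M$. Set $\partial_\theta=\cos\theta\,\partial_X-\sin\theta\,\partial_S$ and let $\E_\theta$ be the projection onto the kernel of its closure. The inequality in question is
\[\tag{$P^*(\rho)$}
\rho\,\|p-\E_\theta p\|_2^2\le\|\partial_\theta p\|_2^2\qquad\text{for all polynomials }p\text{ and all }\theta\in[0,\pi/2].
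\]
Its classical meaning is a Poincar\'e inequality for the law of $X$ given the noisy observation $\sin\theta\,X+\cos\theta\,S$. We do not ask that the kernel be generated by this observation.

The main result, Theorem~\ref{t:main}, states that under $P^*(\rho)$ the algebra $M$ is generated by a free semicircular family $S'$, and that this family satisfies the sharp transportation--information inequality
\begin{equation}\label{e:wi}
\sum_j\|X_j-S_j'\|_2^2\le\sum_j\|\xi_j-X_j\|_2^2 .
\end{equation}
It also holds relative to additional variables, in which case $L(\F_d)$ splits off $M$ as a free factor.

The relative version allows one degenerate direction. Suppose that $M$ is generated by $X$ and one more variable $y$, self-adjoint or unitary, which has a conjugate variable. If \eqref{e:be} holds for the variables $X$ alone, then
\[
M=W^*(y)*W^*(S')\cong L(\F_{d+1})
\]
(Theorem~\ref{t:be}). For instance, every solution of the loop equations of the two-matrix model
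\[
V(A,B)=\tfrac12(A^2+B^2)+\tfrac g4(A^4+B^4)-\tfrac h2[A,B]^2,\qquad g,h\ge0,
\]
of Kazakov and Zheng \cite{KZ} generates $L(\F_2)$. This potential is not convex when $h$ is large compared with $g$. The conclusion persists if the potential of $B$ is replaced by any polynomial. In particular all these solutions admit matrix approximations, which general tuples do not \cite{JNVWY}. According to \cite{OAI}, the factors $L(\F_d)$, $d\ge2$, are mutually isomorphic; we do not use this.

The proof solves no Monge--Amp\`ere equation and no stochastic differential equation. The kernels of $\partial_\theta$ form a path of subalgebras from $M$ to $W^*(S)$. We compose the conditional expectations onto them along a fine partition. The Poincar\'e inequality shows that these products converge and lose no norm, and a completely positive trace preserving unitary is an isomorphism.

Several ingredients have a history. Transport along a gapped family of projections is Kato's adiabatic theorem \cite{K}, and its many-body form is \cite{BMNS}. Transport along the heat flow is the method of \cite{OV,KM}, adapted to free probability in \cite{J}. The commutation relation \eqref{e:comm} is of the kind used by Dabrowski \cite{D2}, and power series estimates for free Laplacians appear in \cite{Sh}.

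We do not treat non-analytic conjugate variables, nor curvature in several unitary variables, and we do not claim that our maps are optimal. The isomorphisms are of von Neumann algebras only, whereas \cite{GS} also identifies the $C^*$-algebras. The latter cannot be expected here, since the spectrum of $y$ may be disconnected.

Section~\ref{S:2} fixes the notation and Section~\ref{S:3} introduces the Laplacians. The Poincar\'e inequality is discussed in Section~\ref{S:4}, and Section~\ref{S:5} shows that it implies transport. Section~\ref{S:6} contains the main theorem and Section~\ref{S:7} the results under convexity assumptions. Section~\ref{S:8} derives the same conclusion from a classical Poincar\'e inequality for random matrices.

\section{Preliminaries}\label{S:2}

Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. We assume that it is generated by self-adjoint elements $Z_1,\dots,Z_n$ and a finite, possibly empty, set $\bg$ which is closed under adjoints. All these generators are called \emph{letters}, and those of $\bg$ form the \emph{background}.

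Choose weights $r_\ell=r_{\ell^*}>\|\ell\|$ for the letters and put $q=\max_\ell\|\ell\|/r_\ell<1$. A word $w$ has a length $|w|$ and a weight $r_w$, the product of the weights of its letters. For a formal series $p=\sum p_ww$ set
\[
\|p\|_{(s)}=\sum_w|p_w|\,s^{|w|}r_w .
\]
Let $\A$ be the $*$-algebra of series with $\|p\|_{(s)}<\infty$ for some $s\in(q,1]$. Such a series converges in $M$, and its sum is also denoted by $p$.

Let $\Hh=L^2(M\bar\otimes M^{\op})=L^2(M)\otimes L^2(M)$. We write
\[
a\cdot(u\otimes v)\cdot b=(a\otimes b)\#(u\otimes v)=au\otimes vb,\qquad (a\otimes b)\#c=acb .
\]
Thus $\#$ is the product of $M\bar\otimes M^{\op}$. The formula $\sigma(a\otimes b)=b^*\otimes a^*$ defines an antiunitary involution of $\Hh$ which preserves this product.

A derivation $\delta$ on formal series, with values in tensors, is \emph{elementary} if it maps each letter to a finite linear combination of tensors $u\otimes v$, where $u,v$ are possibly empty words in the background. For $p\in\A$ the series $\delta p$ converges in $M\bar\otimes M^{\op}$, and $\|\delta p\|\le C_s\|p\|_{(s)}$ for $s>q$. We need two examples.
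\begin{itemize}
\item The difference quotient $\partial_j$ maps $Z_j$ to $1\otimes1$ and the other letters to $0$. For $v\in\R^n$ we put $\partial_v=\sum v_j\partial_j$.
\item If $\bg=\{y,y^*\}$ with $y$ self-adjoint or unitary, then $\delta_y$ kills the $Z_j$ and $\delta_yy=1\otimes1$. In the unitary case $\delta_yy^*=-y^*\otimes y^*$.
\end{itemize}
If $\bg=\{y,y^*\}$, then
\begin{equation}\label{e:voi}
p\otimes1-1\otimes p=\sum_j\partial_jp\#(Z_j\otimes1-1\otimes Z_j)+\delta_yp\#(y\otimes1-1\otimes y),
\end{equation}
because both sides are derivations which agree on the letters. If $\bg$ is empty, the same holds without the last term. This is the identity behind Voiculescu's Poincar\'e inequality (see \cite{D1}).

A \emph{conjugate variable} for $\delta$ is an $\eta\in L^2(M)$ with $\tau(\eta p)=(\tau\otimes\tau)(\delta p)$ for all polynomials $p$, and hence for all $p\in\A$. If it exists, then for words $a,b$,
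\[
(\tau\otimes\tau)(a\cdot\delta p\cdot b)=\tau(\eta\,apb)-(\tau\otimes\tau)(\delta a\cdot pb+ap\cdot\delta b).
\]
The right hand side is bounded by a multiple of $\|p\|_2$. Hence $\delta$ is a well defined closable operator from $L^2(M)$ to $\Hh$. For $\partial_j$, with conjugate variable $\xi_j$, this computation gives Voiculescu's formula \cite{V}
\begin{equation}\label{e:adj}
\partial_j^*(a\otimes b)=a\xi_jb-a\,(\tau\otimes1)(\partial_jb)-(1\otimes\tau)(\partial_ja)\,b .
\end{equation}

\begin{definition}
We say that $Z$ has analytic conjugate variables (relative to $\bg$) if, for some choice of weights, each $\partial_j$ has a conjugate variable $\xi_j$ which is given by a series with $\|\xi_j\|_{(1)}<\infty$.
\end{definition}

This is assumed from now on. It holds for every solution of the loop equations of a polynomial potential.

We use two facts from \cite[Section 3]{V}. A standard semicircular element is its own conjugate variable. Conjugate variables do not change when one adjoins letters which are free from $M$.

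\section{The free Laplacians}\label{S:3}

Let $E\subset\R^n$ be a subspace and $P$ the orthogonal projection onto it. Write $\partial p=(\partial_1p,\dots,\partial_np)\in\Hh^n$ and $\partial_Ep=P\partial p$. The Laplacian along $E$ is the non-negative self-adjoint operator
\[
A=A_E=\partial_E^*\overline{\partial_E}.
\]
By \eqref{e:adj}, it acts on a word $w$ by
\begin{equation}\label{e:A}
Aw=\sum_{i,j}P_{ij}\Big(\sum_{w=aZ_ib}a\xi_jb\ -\ 2\sum_{w=aZ_icZ_jb}\tau(c)\,ab\Big).
\end{equation}
We use the same formula to define $A$ on series.

\begin{proposition}\label{p:1}
\begin{enumerate}
\item $A$ maps $\A$ into itself. For each $p\in\A$ there are $s>q$ and $C$ such that $\|A^mp\|_{(s)}\le C^{m+1}m!$ for all $m$. The polynomials are a core for $A$.
\item $\ker A=\ker\overline{\partial_E}=L^2(K_E)$ for a von Neumann subalgebra $K_E\subset M$ which contains $\bg$. We denote by $\E_E$ the trace preserving conditional expectation onto $K_E$.
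\item For every elementary derivation $\delta$ and every $p\in\A$,
\begin{equation}\label{e:comm}
\delta Ap=(A\otimes1+1\otimes A)\,\delta p+\sum_j(\partial_Ep)_j\#\delta\xi_j .
\end{equation}
Consequently,
\begin{equation}\label{e:boch}
\Re\langle\delta Ap,\delta p\rangle\ge\Re\sum_j\big\langle(\partial_Ep)_j\#\delta\xi_j,\ \delta p\big\rangle .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\|p\|_{(s_1)}<\infty$ and $q<s_0<s_1\le1$. For $s\in[s_0,1]$ and any word $c$ we have $|\tau(c)|\le(q/s_0)^{|c|}\|c\|_{(s)}$. In the second inner sum of \eqref{e:A}, fix the position of $Z_i$ and sum this geometric bound over $|c|$. We obtain $\|Aw\|_{(s)}\le C|w|\,\|w\|_{(s)}$.

For $s_0\le s'<s\le s_1$ we have $|w|(s'/s)^{|w|}\le(s-s')^{-1}$, and so $\|Ap\|_{(s')}\le C(s-s')^{-1}\|p\|_{(s)}$. Passing from $s_1$ to $s_0$ in $m$ equal steps gives
\[
\|A^mp\|_{(s_0)}\le\Big(\frac{Cm}{s_1-s_0}\Big)^m\|p\|_{(s_1)},
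\]
which is the stated bound.

The truncations of $p$ converge in the graph norm, so the formal and the operator meanings of $Ap$ agree. Every element of $\A$ is an analytic vector. By Nelson's theorem \cite{N}, $A$ is essentially self-adjoint on $\A$, and therefore on the polynomials.

(2) The derivation $\partial_E$ is closable and real, that is, $\partial_E(p^*)=\sigma(\partial_Ep)$. By Sauvageot's theorem (\cite{Sa}, see also \cite[Section 2]{Pe}), the maps $e^{-tA}$ associated with such a derivation are unital, completely positive and trace preserving on $M$. By the Kadison--Schwarz inequality, their fixed points form a von Neumann algebra $K_E$. As $t\to\infty$, $e^{-tA}$ converges to the projection onto $\ker A$, which therefore maps $M$ onto $K_E$.

(3) Apply $\delta$ to \eqref{e:A}. The terms in which it hits the inserted $\xi_j$ make up the last sum of \eqref{e:comm}. In every other term it hits a letter of $a$ or of $b$, so the letters of $w$ used by $A$ all lie on one side of the tensor sign. Since $A$ commutes with multiplication by background words, these terms are exactly those of $(A\otimes1+1\otimes A)\delta w$. The estimates of (1) extend the identity from words to $\A$. Finally, $A\otimes1+1\otimes A\ge0$ gives \eqref{e:boch}.
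\end{proof}

\section{Poincar\'e Inequality}\label{S:4}

\begin{definition}
We say that $P(\rho)$ holds along $E$ if, for all polynomials $p$,
\begin{equation}\label{e:P}
\rho\,\|p-\E_Ep\|_2^2\le\|\partial_Ep\|_2^2 .
\end{equation}
\end{definition}

Since the polynomials are a core, \eqref{e:P} says that the spectrum of $A_E$ lies in $\{0\}\cup[\rho,\infty)$. It is therefore equivalent to
\begin{equation}\label{e:Pd}
\rho\,\|\partial_Ep\|_2^2\le\|A_Ep\|_2^2\qquad\text{for all polynomials }p.
\end{equation}
For the Haar measure on the circle, the counterpart of $A_E$ is the operator $\mathcal N$ of \cite{P}, and these are the two forms $I\le\mathcal N$ and $\mathcal N\le\mathcal N^2$ of the Poincar\'e inequality given there.

The inequality controls derivatives in \emph{all} directions, not only along $E$. Let $D=(\delta_1,\dots,\delta_m)$ be a list of elementary derivations which have conjugate variables, and suppose that the list contains $\partial_1,\dots,\partial_n$. Let $H\subset L^2(M)$ be the completion of $\A$ for the norm $\|p\|_H^2=\|p\|_2^2+\|Dp\|_2^2$. Denote by $\Lambda$ the norm of the bounded operator
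\[
\Hh^n\to\Hh^m,\qquad(k_j)_j\mapsto\Big(\sum_jk_j\#\delta_a\xi_j\Big)_a .
\]
It does not depend on $E$.

\begin{proposition}\label{p:2}
If $P(\rho)$ holds along $E$, then $\E_E$ maps $H$ into $H$ and
\begin{equation}\label{e:grad}
\|D\E_Ef\|_2\le\|Df\|_2+\frac\Lambda\rho\,\|\partial_Ef\|_2,\qquad f\in H.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde A$ be the closure in $H$ of $A|_\A$. It exists because $A$ is closed in $L^2(M)$. By \eqref{e:boch}, every $f$ in its domain satisfies
\begin{equation}\label{e:acc}
\Re\langle D\tilde Af,Df\rangle\ge-\Lambda\|\partial_Ef\|_2\|Df\|_2,\qquad\langle\tilde Af,f\rangle\ge0 .
\end{equation}
Hence any $C^1$ solution in $H$ of $\dot f_t=-\tilde Af_t$ satisfies $\|f_t\|_H\le e^{\Lambda t}\|f_0\|_H$.

We first construct such solutions. Call $f$ \emph{$r$-analytic} if it lies in the domain of all powers of $\tilde A$ and $\sup_kr^k\|\tilde A^kf\|_H/k!<\infty$. For such an $f$ and $0\le t\le r/2$, put $f_t=\sum_k(-t)^k\tilde A^kf/k!$. As $\tilde A$ is closed, each of the curves $t\mapsto\tilde A^kf_t$ is well defined and solves the equation. Thus $\|\tilde A^kf_t\|_H\le e^{\Lambda t}\|\tilde A^kf\|_H$, and $f_t$ is again $r$-analytic, with the same $r$. The construction can be repeated, and yields a solution for all $t\ge0$. It solves $\dot f_t=-Af_t$ in $L^2(M)$, so $f_t=e^{-tA}f$.

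By Proposition~\ref{p:1}(1), this applies to $f=p\in\A$. The spectral gap gives $\|\partial_Ef_t\|_2\le e^{-\rho t}\|\partial_Ep\|_2$. By \eqref{e:acc},
\[
\frac d{dt}\|Df_t\|_2^2\le2\Lambda e^{-\rho t}\|\partial_Ep\|_2\,\|Df_t\|_2,
\]
and so $\|Df_t\|_2\le\|Dp\|_2+(\Lambda/\rho)\|\partial_Ep\|_2$. As $t\to\infty$, $f_t$ converges to $\E_Ep$ in $L^2(M)$ and stays bounded in $H$. It therefore converges weakly in $H$, which proves \eqref{e:grad} for $p$. The general case follows by density.
\end{proof}

\section{Poincar\'e implies Transport}\label{S:5}

\begin{theorem}\label{t:ad}
Let $(E_t)_{t\in[0,1]}$ be subspaces of $\R^n$ whose projections satisfy $\|P_t-P_s\|\le L|t-s|$. Assume that $P(\rho)$ holds along every $E_t$, with the same $\rho>0$. Write $K_t=K_{E_t}$ and $\E_t=\E_{E_t}$. Then the limit
\[
\Phi(a)=\lim_{k\to\infty}\E_1\E_{1-2^{-k}}\cdots\E_{2\cdot2^{-k}}\E_{2^{-k}}(a),\qquad a\in K_0,
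\]
exists in $L^2(M)$ and defines a trace preserving $*$-isomorphism of $K_0$ onto $K_1$. It is the identity on $\bigcap_tK_t$.
\end{theorem}

\begin{proof}
Take $D=\partial$ in Proposition~\ref{p:2} and let $H_t=H\cap L^2(K_t)$. This space contains $\E_t\A$, so it is dense in $L^2(K_t)$.

If $f\in H_s$, then $P_s\partial f=0$, and so $\|P_t\partial f\|_2\le L|t-s|\,\|\partial f\|_2$. Together with \eqref{e:P} and \eqref{e:grad}, this gives $\E_tf\in H_t$ and
\begin{align}
\|f-\E_tf\|_2&\le c\,|t-s|\,\|\partial f\|_2,\qquad c=L/\sqrt\rho,\label{e:s1}\\
\|\partial\E_tf\|_2&\le\big(1+\Lambda L|t-s|/\rho\big)\|\partial f\|_2 .\label{e:s2}
\end{align}

For a partition $\pi=\{0=t_0<\dots<t_k=1\}$ with mesh $|\pi|$, let $U_\pi=\E_{t_k}\cdots\E_{t_0}$. Fix $f\in H_0$ and $g\in H_1$, and consider the partial products
\[
f_{t_i}=\E_{t_i}\cdots\E_{t_0}f\in H_{t_i},\qquad g_{t_i}=\E_{t_i}\cdots\E_{t_k}g\in H_{t_i}.
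\]
Put $G=e^{\Lambda L/\rho}$. By \eqref{e:s2}, for every partition,
\begin{equation}\label{e:s3}
\|\partial f_{t_i}\|_2\le G\|\partial f\|_2,\qquad\|\partial g_{t_i}\|_2\le G\|\partial g\|_2 .
\end{equation}

\emph{No norm is lost in the limit.} By Pythagoras' theorem, \eqref{e:s1} and \eqref{e:s3},
\begin{equation}\label{e:s4}
\|f\|_2^2-\|U_\pi f\|_2^2=\sum_i\|f_{t_{i-1}}-\E_{t_i}f_{t_{i-1}}\|_2^2\le c^2G^2|\pi|\,\|\partial f\|_2^2 .
\end{equation}

\emph{The products converge.} Insert a point $t$ between two consecutive points $a<b$ of $\pi$. This changes $\langle U_\pi f,g\rangle$ by
\[
-\langle(1-\E_t)f_a,g_b\rangle=-\langle(1-\E_t)f_a,(1-\E_t)g_b\rangle .
\]
By \eqref{e:s1} and \eqref{e:s3}, the change is at most $c^2G^2(t-a)(b-t)\|\partial f\|_2\|\partial g\|_2$ in absolute value. The same insertion lowers the sum of the squared lengths of the intervals by $2(t-a)(b-t)$, and this sum is initially at most $|\pi|$. Inserting points one at a time, we find for every refinement $\pi'$ of $\pi$ that
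\[
|\langle(U_{\pi'}-U_\pi)f,g\rangle|\le\tfrac12c^2G^2|\pi|\,\|\partial f\|_2\|\partial g\|_2 .
\]
Now choose $g=(U_{\pi'}-U_\pi)f$. It lies in $H_1$, and $\|\partial g\|_2\le2G\|\partial f\|_2$ by \eqref{e:s3}. Therefore
\[
\|(U_{\pi'}-U_\pi)f\|_2^2\le c^2G^3|\pi|\,\|\partial f\|_2^2 .
\]

The $U_\pi$ are contractions. Along the dyadic partitions they thus converge strongly on $L^2(K_0)$ to an operator $\Phi$ with values in $L^2(K_1)$, and $\Phi$ is an isometry by \eqref{e:s4}. The same argument for the reversed path shows that $U_\pi^*$ converges strongly on $L^2(K_1)$ to an isometry, which must be $\Phi^*$. Hence $\Phi$ is unitary.

\emph{The limit is multiplicative.} Each $U_\pi$ and $U_\pi^*$ is unital, completely positive and trace preserving. So $\Phi:K_0\to K_1$ and its inverse $\Phi^*:K_1\to K_0$ have the same properties. For $a\in K_0$, the Kadison--Schwarz inequality gives $\Phi(a^*a)-\Phi(a)^*\Phi(a)\ge0$. The trace of this element is $\|a\|_2^2-\|\Phi(a)\|_2^2=0$, so it vanishes. By polarization, $\Phi$ is multiplicative. The last assertion is clear from the formula for $\Phi$.
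\end{proof}

\section{Free group factors}\label{S:6}

In order to apply Theorem~\ref{t:ad}, we have to identify the kernels at the two ends of a path.

\begin{lemma}\label{l:1}
Let $M=M_1*M_2$, where each factor is generated by letters as in Section~\ref{S:2}. Let $E$ consist of directions of $M_1$ only, and let $K$ be the corresponding kernel in $M_1$. Then the kernel in $M$ is $K*M_2$.
\end{lemma}

\begin{proof}
The space $L^2(M)$ is the orthogonal sum of $L^2(M_2)$, on which $A$ vanishes, and of the spaces
\[
L^2(M_2)\otimes L^2_0(M_1)\otimes L^2_0(M_2)\otimes\cdots\otimes L^2_0(M_1)\otimes L^2(M_2),
\]
where $L^2_0$ denotes the elements of trace zero. The latter are spanned by products $c_0a_1c_1\cdots a_mc_m$ of polynomials $a_i\in M_1$ and $c_i\in M_2$, all centered except possibly $c_0$ and $c_m$.

Apply \eqref{e:A} to such a product. A term in which the two letters come from different factors $a_k$ and $a_l$, $k<l$, carries a coefficient $\tau(u\,c_ka_{k+1}\cdots c_{l-1}\,v)$ with $u,v\in M_1$. This vanishes by freeness. Thus
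\[
A(c_0a_1\cdots a_mc_m)=\sum_kc_0a_1\cdots(Aa_k)\cdots a_mc_m .
\]
So on each summand, $A$ is the sum of the Laplacians of $M_1$ acting on the separate tensor factors. This sum is essentially self-adjoint on the tensors of polynomials, by Proposition~\ref{p:1}(1). Its kernel is obtained by replacing each $L^2_0(M_1)$ with $L^2_0(K)$, and these kernels add up to $L^2(K*M_2)$.
\end{proof}

\begin{lemma}\label{l:2}
Let $K=K_{\R^n}$.
\begin{enumerate}
\item If $\bg$ is empty, then $K=\C$.
\item Let $\bg=\{y,y^*\}$ with $y$ self-adjoint or unitary. Assume that $\delta_y$ has a conjugate variable and that $P(\rho)$ holds along $\R^n$. Then $K=W^*(y)$, and this algebra is diffuse.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{e:voi}, $f\in\ker\overline\partial$ implies $f\otimes1=1\otimes f$, so $f$ is a scalar.

(2) Use Proposition~\ref{p:2} with $D=(\partial,\delta_y)$. It shows that $H\cap L^2(K)$ is dense in $L^2(K)$. For $f$ in this space, \eqref{e:voi} becomes
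\[
f\otimes1-1\otimes f=\delta_yf\#(y\otimes1-1\otimes y).
\]
Let $\mu$ be the distribution of $y$ and $e$ the projection onto $L^2(W^*(y))=L^2(\mu)$. It commutes with left and right multiplication by $y$. Set $g=(1-e)f$ and apply $e\otimes(1-e)$ to the identity above. We obtain a function $k\in L^2(\mu;L^2(M))$ such that
\[
g=(y-z)\,k(z)\qquad\text{for $\mu$-almost every }z .
\]
Let $\nu(B)=\|1_B(y)g\|_2^2$, a measure which is absolutely continuous with respect to $\mu$. The spectral theorem gives
\[
\iint\frac{\mu(dz)\,\nu(dw)}{|z-w|^2}\le\int\|k(z)\|_2^2\,\mu(dz)<\infty .
\]
On the line or on the circle, the derivative of $\mu$ with respect to length is positive or infinite at $\mu$-almost every point $w$. At such a point,
\[
\int\frac{\mu(dz)}{|z-w|^{2}}\ge\sup_{r>0}\frac{\mu\{z:|z-w|\le r\}}{r^{2}}=\infty .
\]
Hence $\nu=0$ and $g=0$. This proves $K=W^*(y)$.

Finally let $\eta$ be the conjugate variable of $\delta_y$ and $R=(\zeta-y)^{-1}$, with $\zeta$ in the upper half plane if $y$ is self-adjoint and $|\zeta|>1$ if $y$ is unitary. Polynomial approximation gives $\tau(R)^2=\tau(\eta R)$, and so $|\tau(R)|^2\le\|\eta\|_2\|R\|$. If $\zeta$ approaches an atom $\lambda$ of $\mu$ along the normal, then the left side is of order $|\zeta-\lambda|^{-2}$ and the right side is of order $|\zeta-\lambda|^{-1}$. Hence $\mu$ has no atoms.
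\end{proof}

Now let $M$ be generated by self-adjoint $X_1,\dots,X_d$ and a background $\bg$, with analytic conjugate variables $\xi_1,\dots,\xi_d$. Let $K\subset M$ be the kernel of $(\partial_1,\dots,\partial_d)$. Take a free semicircular family $S=(S_1,\dots,S_d)$ and form $\widetilde M=M*W^*(S)$. There the tuple $Z=(X,S)$ has the analytic conjugate variables $(\xi,S)$. Let $E_\theta\subset\R^{2d}$ be spanned by the orthonormal vectors
\[
v_j=\cos\theta\,e_j-\sin\theta\,e_{d+j},\qquad j=1,\dots,d,
\]
and write $K_\theta$ and $\E_\theta$ for the corresponding kernel and expectation.

\begin{definition}
We say that $X$ satisfies $P^*(\rho)$ if $P(\rho)$ holds in $\widetilde M$ along $E_\theta$ for every $\theta\in[0,\pi/2]$.
\end{definition}

\begin{theorem}\label{t:main}
Assume that $X$ satisfies $P^*(\rho)$ for some $\rho>0$. Then $M$ contains a free semicircular family $S'=(S_1',\dots,S_d')$, free from $K$, such that
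\[
M=K*W^*(S')
\]
and \eqref{e:wi} holds. Moreover:
\begin{enumerate}
\item if $\bg$ is empty, then $M=W^*(S')\cong L(\F_d)$;
\item if $\bg=\{y,y^*\}$, where $y$ is self-adjoint or unitary and $\delta_y$ has a conjugate variable, then $M=W^*(y)*W^*(S')\cong L(\F_{d+1})$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{l:1}, $K_0=K*W^*(S)$. By Lemma~\ref{l:1} and Lemma~\ref{l:2}(1) applied to $S$, we have $K_{\pi/2}=M$. An element of $K$ is an $L^2$ limit of polynomials $p$ not involving $S$ such that $\partial p\to0$. Hence $K\subset K_\theta$ for every $\theta$.

Apply Theorem~\ref{t:ad} to the path which runs from $\theta=\pi/2$ to $\theta=0$. It gives a trace preserving isomorphism
\[
\Phi:M\to K*W^*(S)
\]
which fixes $K$. The family $S'=\Phi^{-1}(S)$ then yields the free product decomposition. Statement (1) follows from Lemma~\ref{l:2}(1). For (2), restrict \eqref{e:Pd} at $\theta=0$ to polynomials not involving $S$. This shows that $P(\rho)$ holds in $M$ along $\R^d$, so Lemma~\ref{l:2}(2) applies.

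It remains to prove \eqref{e:wi}. We use the $L^2$ norm of $d$-tuples and set
\[
Y_\theta=\sin\theta\,X+\cos\theta\,S,\qquad W_\theta=\cos\theta\,X-\sin\theta\,S .
\]
The entries of $Y_\theta$ lie in $K_\theta$, and $Y_{\theta+h}=\cos h\,Y_\theta+\sin h\,W_\theta$. The conjugate variables of the $\partial_{v_j}$ form the tuple $W_\theta+\cos\theta\,(\xi-X)$. They are orthogonal to $K_\theta$, so $\E_\theta W_\theta=-\cos\theta\,\E_\theta(\xi-X)$. Therefore
\[
\|\E_\theta Y_{\theta+h}-Y_\theta\|_2\le h\cos\theta\,\|\xi-X\|_2+O(h^2),
\]
uniformly in $\theta$. Since the expectations are contractions, these errors add up along the products which define $\Phi$. As $Y_{\pi/2}=X$ and $Y_0=S$, we conclude that
\[
\|X-S'\|_2=\|\Phi(X)-S\|_2\le\|\xi-X\|_2\int_0^{\pi/2}\cos\theta\,d\theta=\|\xi-X\|_2 .\qedhere
\]
\end{proof}

Equality holds in \eqref{e:wi} when $X$ is a scalar translate of a free semicircular family.

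\section{Transport under convexity in all but one direction}\label{S:7}

We keep the setting of Theorem~\ref{t:main}. Condition \eqref{e:be} refers only to the derivatives in $X$, and says nothing about convexity in the background variables.

\begin{theorem}\label{t:be}
If \eqref{e:be} holds, then $X$ satisfies $P^*(\min(\kappa,1))$. Consequently $M=K*W^*(S')$. Without background, $M\cong L(\F_d)$. With one additional self-adjoint or unitary variable which has a conjugate variable, $M\cong L(\F_{d+1})$.
\end{theorem}

\begin{proof}
Fix $\theta$ and a polynomial $p$, and put $k_j=\partial_{v_j}p$. The conjugate variable of $\partial_{v_j}$ is $\cos\theta\,\xi_j-\sin\theta\,S_j$. Its image under $\partial_{v_i}$ is
\[
J_{ji}=\cos^2\theta\,\partial_i\xi_j+\sin^2\theta\,\delta_{ij}\,1\otimes1 .
\]
By \eqref{e:be}, $\Re J\ge\min(\kappa,1)$ in $M_d(M\bar\otimes M^{\op})$, and hence also in $M_d(\widetilde M\bar\otimes\widetilde M^{\op})$. Summing \eqref{e:boch} over $\delta=\partial_{v_1},\dots,\partial_{v_d}$ gives
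\[
\|A_{E_\theta}p\|_2^2=\sum_i\langle\partial_{v_i}A_{E_\theta}p,k_i\rangle\ge\Re\sum_{i,j}(\tau\otimes\tau)(k_j\#J_{ji}\#k_i^*)\ge\min(\kappa,1)\sum_i\|k_i\|_2^2 .
\]
This is \eqref{e:Pd}. The rest is Theorem~\ref{t:main}.
\end{proof}

\begin{remark}\rm
Condition \eqref{e:be} follows from ordinary convexity. Let $\xi$ be the cyclic gradient in $X$ of a self-adjoint polynomial $V$, and let $s$ be a standard semicircular element free from $M$. Suppose that $X\mapsto\tau(V)-\frac\kappa2\|X\|_2^2$ is convex on the self-adjoint tuples of $M*W^*(s)$, the background being fixed.

The map $k\mapsto k\#s$ is an isometry of bimodules. If $\sigma k_j=k_j$ for all $j$, the second derivative in the self-adjoint direction $(k_j\#s)_j$ gives
\[
\sum_{i,j}\langle\partial_i\xi_j\#k_i,k_j\rangle\ge\kappa\sum_j\|k_j\|_2^2 .
\]
The entries $\partial_i\xi_j$ are fixed by $\sigma$, so this implies \eqref{e:be}. If the letters are a limit of matrices, then convexity on matrices suffices, because $M*W^*(s)$ embeds in a matrix ultraproduct. Thus Theorem~\ref{t:be} contains the known isomorphisms of von Neumann algebras for uniformly convex polynomial potentials.
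\end{remark}

In the next statement, a solution of the loop equations is any tuple of bounded operators in a tracial von Neumann algebra which satisfies \eqref{e:sd}, with $\xi$ the cyclic gradient of $V$. For a unitary $U$, the loop equation is \eqref{e:sd} for the derivation $U\mapsto U\otimes1$, $U^*\mapsto-1\otimes U^*$. Applied to $U^*p$, it shows that $\delta_U$ has a conjugate variable.

\begin{corollary}\label{c:1}
Let $W,W_1,\dots,W_d$ be real polynomials with $W_j''\ge\kappa>0$. No condition is imposed on $W$.
\begin{enumerate}
\item For $h\ge0$ and $c\in\R$, every solution of the loop equations of
\[
V(A,B)=W_1(A)+W(B)-\tfrac c2(AB+BA)-\tfrac h2[A,B]^2
\]
generates $L(\F_2)$.
\item For every real trigonometric polynomial $Q$, every solution of the loop equations of
\[
V(X,U)=Q(U)+\sum_{j=1}^d\Big(W_j(X_j)+\tfrac12(X_j-UX_jU^*)^2\Big),\qquad U\text{ unitary},
\]
generates $L(\F_{d+1})$.
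\item For $h\ge0$, every solution of the loop equations of $V=\sum_jW_j(X_j)-\frac h2\sum_{i<j}[X_i,X_j]^2$ generates a free product $K*L(\mathbb Z)$ with $X_2,\dots,X_d\in K$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a self-adjoint letter $x$, the element $\partial W_j'(x)$ is the function $(W_j'(a)-W_j'(b))/(a-b)\ge\kappa$ evaluated at $(x\otimes1,1\otimes x)$.

In (1) take $y=B$. Then $\xi_A=W_1'(A)-cB+h[B,[B,A]]$, and
\[
\partial_A\xi_A=\partial W_1'(A)+h(B\otimes1-1\otimes B)^2\ge\kappa .
\]
The same computation, with background $X_2,\dots,X_d$, proves (3). In (2) take $y=U$. The matrix $[\partial_i\xi_j]$ is diagonal, with entries
\[
\partial W_j'(X_j)+2-U\otimes U^*-U^*\otimes U\ge\kappa .
\]
In all three cases Theorem~\ref{t:be} applies.
\end{proof}

\section{Back to the classical Poincar\'e inequality}\label{S:8}

The hypothesis $P^*(\rho)$ can be checked on matrices, with no reference to convexity. Let $V$ be a self-adjoint polynomial, and let $X^N$ be a $d$-tuple of $N\times N$ Hermitian matrices with density proportional to $e^{-N\Tr V}$. Let $X$ be a bounded tuple such that, along some sequence of sizes $N$,
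\[
\tr_N\,p(X^N)\to\tau(p(X))\quad\text{in }L^r,\text{ for all }r<\infty\text{ and all polynomials }p.
\]
Integration by parts shows that $X$ solves the loop equations of $V$. Take an independent tuple $G^N$ of GUE matrices and put
\[
Y^N_\theta=\sin\theta\,X^N+\cos\theta\,G^N,\qquad W^N_\theta=\cos\theta\,X^N-\sin\theta\,G^N .
\]
Up to an affine change of variables, the conditional law $\nu$ of $W_\theta^N$ given $Y_\theta^N$ is the original model with an extra mass term and an external field. Measures of this kind are the ones used in stochastic localization and in the Polchinski flow (see \cite{BBD}).

\begin{theorem}\label{t:mat}
Suppose that there is $\rho>0$ such that for each $\theta\in(0,\pi/2)$, with probability tending to one, $\nu$ satisfies
\[
N\rho\,\Var_\nu(F)\le\int|\nabla F|^2d\nu
\]
for all smooth $F\in L^2(\nu)$, the gradient being taken in the Hilbert--Schmidt metric. Then $X$ satisfies $P^*(\rho)$, and $W^*(X)\cong L(\F_d)$.
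\end{theorem}

\begin{proof}
Let $\mathcal L=-\frac1N\Delta+\nabla\Tr\big(V(X)+\frac12\sum G_j^2\big)\cdot\nabla$, with all derivatives taken in the variable $W_\theta^N$. For a polynomial function $F$,
\[
\frac1N\int|\nabla F|^2d\nu=\int\overline{\Big(F-\int F\,d\nu\Big)}\,\mathcal LF\,d\nu .
\]
On the event where the Poincar\'e inequality holds, the Cauchy--Schwarz inequality therefore gives
\[
\frac\rho N\int|\nabla F|^2d\nu\le\int|\mathcal LF|^2d\nu .
\]
Apply this to the entries of a noncommutative polynomial $p(X^N,G^N)$, sum over the entries and divide by $N$. An orthonormal basis $(b)$ of the Hermitian matrices satisfies $\sum_bbab=\Tr(a)1$. Hence the left side is the integral of $\rho\|\partial_{E_\theta}p\|_2^2$, computed with $\tr_N\otimes\tr_N$. For the same reason, $\mathcal Lp$ is given by \eqref{e:A} with $\tr_N$ in place of $\tau$.

Both integrands are thus polynomials in normalized traces of words in $(X^N,G^N)$. By Wick's formula, applied conditionally on $X^N$, these traces converge in every $L^r$ to the moments of $(X,S)$. Taking expectations over the good event and letting $N\to\infty$, we obtain \eqref{e:Pd} along $E_\theta$ for $\theta\in(0,\pi/2)$. Both sides of \eqref{e:Pd} are continuous in $\theta$, so it also holds at the endpoints. Theorem~\ref{t:main} completes the proof.
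\end{proof}

We do not know whether a Poincar\'e or Log-Sobolev inequality for the law of $X^N$ alone, without conditioning, leads to the same conclusion.

\begin{thebibliography}{99}

\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Comm. Math. Phys. \textbf{309} (2012).

\bibitem{BBD} R. Bauerschmidt, T. Bodineau and B. Dagallier, \emph{Stochastic dynamics and the Polchinski equation: an introduction}, Probab. Surv. \textbf{21} (2024).

\bibitem{Bi} P. Biane, \emph{Logarithmic Sobolev inequalities, matrix models and free entropy}, Acta Math. Sin. \textbf{19} (2003).

\bibitem{BV} P. Biane and D. Voiculescu, \emph{A free probability analogue of the Wasserstein metric on the trace-state space}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{CGP} A. Chandra, M. Gordina and M. Peev, \emph{Free Bakry--\'Emery calculus}, arXiv:2608.23948.

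\bibitem{D1} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. \textbf{258} (2010).

\bibitem{D2} Y. Dabrowski, \emph{A free stochastic partial differential equation}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{50} (2014).

\bibitem{DGS} Y. Dabrowski, A. Guionnet and D. Shlyakhtenko, \emph{Free transport for convex potentials}, arXiv:1701.00132.

\bibitem{Di1} C.-P. Diez, \emph{Obata's rigidity theorem in free probability}, arXiv:2603.05466.

\bibitem{Di2} C.-P. Diez, \emph{Convexity, the spectrum of free Laplacians and geometric consequences: a free KLS bound}, arXiv:2610.22109.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014).

\bibitem{HPU} F. Hiai, D. Petz and Y. Ueda, \emph{Free transportation cost inequalities via random matrix approximation}, Probab. Theory Related Fields \textbf{130} (2004).

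\bibitem{J} D. Jekel, \emph{Conditional expectation, entropy, and transport for convex Gibbs laws in free probability}, Int. Math. Res. Not. (2022), arXiv:1906.10051.

\bibitem{JLS} D. Jekel, W. Li and D. Shlyakhtenko, \emph{Tracial smooth functions of non-commuting variables and the free Wasserstein manifold}, Dissertationes Math. \textbf{580} (2022).

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{K} T. Kato, \emph{On the adiabatic theorem of quantum mechanics}, J. Phys. Soc. Japan \textbf{5} (1950).

\bibitem{KZ} V. Kazakov and Z. Zheng, \emph{Analytic and numerical bootstrap for one-matrix model and ``unsolvable'' two-matrix model}, J. High Energy Phys. (2022).

\bibitem{KM} Y.-H. Kim and E. Milman, \emph{A generalization of Caffarelli's contraction theorem via (reverse) heat flow}, Math. Ann. \textbf{354} (2012).

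\bibitem{LP} M. Ledoux and I. Popescu, \emph{Mass transportation proofs of free functional inequalities, and free Poincar\'e inequalities}, J. Funct. Anal. \textbf{257} (2009).

\bibitem{N} E. Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959).

\bibitem{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.

\bibitem{OV} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. \textbf{173} (2000).

\bibitem{Pe} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. \textbf{175} (2009).

\bibitem{P} I. Popescu, \emph{Free functional inequalities on the circle}, Adv. Math. \textbf{330} (2018).

\bibitem{Sa} J.-L. Sauvageot, \emph{Quantum Dirichlet forms, differential calculus and semigroups}, in Quantum Probability and Applications V, Lecture Notes in Math. \textbf{1442}, Springer, 1990.

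\bibitem{Sh} D. Shlyakhtenko, \emph{Lower estimates on microstates free entropy dimension}, Anal. PDE \textbf{2} (2009).

\bibitem{V} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory V}, Invent. Math. \textbf{132} (1998).

\end{thebibliography}

\end{document}
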